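# Standing shocks and open ASEP on the coexistence line in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the asymmetric simple exclusion process (ASEP) in dimension $d\ge2$, with a drift along one axis and symmetric jumps in the other directions. For $d\geq4$ we show that the shock of open ASEP on the coexistence line stays at the center of an infinite slab and has bounded width. This yields, for every $0<\rho<1/2$, an extremal stationary measure of ASEP on $\mathbb Z^d$ which is not a product measure and has densities $\rho$ and $1-\rho$ at the two ends. The dimension is sharp: standing shocks of finite width exist if and only if $d\ge4$. We also prove that the large scale fluctuations of the shock are given by the Edwards–Wilkinson equation for all $d\geq2$, and by the Gaussian free field for the standing shock.

## 1. Introduction and main results

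### 1.1. Preface

On the coexistence line of open ASEP the low and high density phases appear together, separated by a shock. In one dimension this shock is delocalized. Its location under the stationary measure is asymptotically uniform, as predicted from the matrix product ansatz [DEHP93] and proved by Y. Wang, J. Wesołowski and Z. Yang [WWY24] using Askey–Wilson signed measures. Finer descriptions were obtained in [BNW24, SY26]. On $\mathbb Z$ the shock is microscopically sharp [FKS91] but moves like a Brownian motion [FF94], so a fixed observer eventually sees an even mixture of the two phases [ABL88]. Accordingly, no stationary measure on $\mathbb Z$ joins two Bernoulli phases with different densities in $(0,1)$ [Lig76, BLM02].

In dimension $d\ge2$ the shock is a surface, and no exact solution is known. The hydrodynamic limit [Rez91] locates it at time $t$ up to an error $o(t)$. Simulations by F. Alexander, Z. Cheng, S. Janowsky and J. Lebowitz [ACJL92] found a width of order $t^{1/4}$ for $d=2$. The physical heuristic behind this exponent treats the shock as an Edwards–Wilkinson surface, and it suggests a width $\sqrt{\log t}$ for $d=3$ and a bounded width for $d\ge4$. A bounded width would produce stationary measures analogous to the Dobrushin states of the Ising model [Dob72]. The stationary measures of exclusion processes on $\mathbb Z^d$ were studied by M. Bramson and T. Liggett [BL05], who found new product examples and raised the problem of which others exist; see [ABBS21] for systems with finitely many lanes. To our knowledge, all previously known stationary measures of nearest neighbor ASEP on $\mathbb Z^d$, $d\ge2$, are mixtures of product measures.

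In this paper we prove that the shock becomes rigid exactly in dimension $d\ge4$. The result holds for every asymmetry, every transverse jump rate and every pair of coexisting densities.

The starting point is that a discrepancy between two coupled systems moves transversally as a simple random walk. This bounds the effect of each Poisson clock on a later observation, and the resulting bound on variances is finite when $d\ge6$. For $d=4,5$ it diverges, because it ignores cancellations among the clocks far from the shock. We recover part of these cancellations wherever the system is close to a Bernoulli measure. In the other direction, an entropy argument shows that small variances force the system to be close to a Bernoulli measure away from the center. The two estimates can be combined precisely when $d\geq4$.

### 1.2. Backgrounds

Let $d=n+1\ge2$. We write sites as $z=(x,y)\in\mathbb Z\times\mathbb Z^n$ and call $x$ the longitudinal and $y$ the transverse coordinate. A *layer* is a set with fixed $x$, and a *line* is a set with fixed $y$. Throughout the paper we fix
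$$0\le q<1,\qquad \kappa>0,\qquad 0<\rho<1/2,$$
and denote
$$\omega=1-2\rho,\qquad \chi=\rho(1-\rho),\qquad j=(1-q)\chi,\qquad v=(1-q)\omega .$$
Subject to exclusion, particles jump by $e_1$ at rate $1$, by $-e_1$ at rate $q$, and by each of $\pm e_2,\dots,\pm e_d$ at rate $\kappa$. The occupation variable of $z$ is $\eta_z$, and $P_t$ is the semigroup. On $\mathbb Z^d$ the Bernoulli measures $\nu_a$ are stationary, and both $\nu_\rho$ and $\nu_{1-\rho}$ carry the current $j$.

The open ASEP lives on the slab $\{1-N,\dots,N\}\times\mathbb Z^n$, with reservoirs of density $\rho$ on the left and $1-\rho$ on the right. Each site of the leftmost layer is filled at rate $\alpha$ and emptied at rate $\gamma$. Each site of the rightmost layer is emptied at rate $\beta$ and filled at rate $\delta$. Here
$$\alpha=\beta=\rho,\qquad \gamma=\delta=q(1-\rho). \tag{1.1}$$
In the parameters of [WWY24] this is the coexistence line $A=C=(1-\rho)/\rho>1$. We denote by $\mu_N$ the stationary measure, which is unique (Section 2.1).

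Let $\rho_x=\rho$ for $x\le0$ and $\rho_x=1-\rho$ for $x\ge1$, and let $\nu_*$ be the product measure with density $\rho_x$ in layer $x$. For a measure $\mu$ that is invariant under transverse translations, we define its profile and its *width* by
$$m_x=\mathbb E_\mu\,\eta_{(x,0)},\qquad u_x=|m_x-\rho_x|,\qquad W(\mu)=\sum_xu_x .$$
The notation $a\lesssim b$ means $a\le Cb$. Unless stated otherwise, constants depend only on $d,q,\kappa,\rho$.

### 1.3. Main results

Our first theorem gives the density profile on the coexistence line.

**Theorem 1.1.** *Assume $d\ge4$. There exist $C,\varepsilon>0$ such that, for every $N$ and every site $(x,y)$ of the slab,*
$$\big|\mathbb E_{\mu_N}\eta_{(x,y)}-\rho_x\big|\le C(1+|x|)^{-1-\varepsilon}.$$
*In particular $\sup_NW(\mu_N)<\infty$.*

**Remark 1.2.** By (2.2) below, $\mu_N$ can be coupled with $\nu_*$ so that the expected number of disagreements in a line is bounded uniformly in $N$. Hence, along any line, the macroscopic profile is a deterministic step at the center, and the centered height function converges to a Brownian motion with variance $\chi$. This contrasts with the uniformly distributed step of [WWY24].

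**Definition 1.3.** A *standing shock* is a stationary measure $\mu$ of ASEP on $\mathbb Z^d$ that is invariant under transverse translations, lies stochastically between $\nu_\rho$ and $\nu_{1-\rho}$, and has $W(\mu)<\infty$.

The next two theorems show that standing shocks exist if and only if $d\ge4$.

**Theorem 1.4.** *Assume $d\ge4$. As $N\to\infty$, the measures $\mu_N$ converge weakly to a standing shock $\mu_*$. It is extremal among all stationary measures of ASEP on $\mathbb Z^d$, it is mixing under transverse translations, and it is not a product measure. Moreover,*
$$\sup_{t\ge0}W(\nu_*P_t)<\infty\qquad\text{and}\qquad \nu_*P_t\Longrightarrow\mu_*\quad\text{as }t\to\infty .$$

**Theorem 1.5.** *Assume $d\in\{2,3\}$. Then there is no standing shock, and $W(\mu_N)\to\infty$. There exists $c>0$ such that, for all large $t$,*
$$\sup_{s\le t}W(\nu_*P_s)\ge\begin{cases}c\,t^{1/4},&d=2,\\ c\sqrt{\log t},&d=3.\end{cases}$$

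To describe the fluctuations of the shock we compare the system with the two pure phases. An *admissible coupling* is a random triple $\eta^-_0\le\eta_0\le\eta_0^+$ whose law is invariant under transverse translations, with $\eta^-_0\sim\nu_\rho$, $\eta_0^+\sim\nu_{1-\rho}$, and $\eta_0$ of finite width. We evolve the three configurations with the same clocks and define
$$S_t(y)=\sum_{x\le0}(\eta_t-\eta_t^-)(x,y)-\sum_{x\ge1}(\eta^+_t-\eta_t)(x,y),\qquad h_t(y)=-S_t(y)/\omega. \tag{1.2}$$
Thus $h_t(y)$ is the position of the shock in line $y$, measured by mass.

For $\eta_0\sim\nu_*$ we take $(\eta_0^-,\eta^+_0)$ independent across sites, with $\eta_0=\eta_0^-$ on $\{x\le0\}$ and $\eta_0=\eta_0^+$ on $\{x\geq1\}$. For a standing shock we take a stationary admissible coupling, which exists by averaging in time. For $\varphi\in C_c^\infty(\mathbb R^n)$ we write $\varphi^\lambda(y)=\lambda^{-1-n/2}\varphi(y/\lambda)$, and we set $\Sigma=2(1-q)\chi/\omega$.

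**Theorem 1.6.** *(i) Assume $d\ge2$ and $\eta_0\sim\nu_*$. As $\lambda\to\infty$,*
$$\{\langle h_{\lambda^2t},\varphi^\lambda\rangle\}_{t,\varphi}\overset{\rm f.d.d.}{\Longrightarrow}\{\langle\mathcal H_t,\varphi\rangle\}_{t,\varphi},$$
*where $\partial_t\mathcal H=\kappa\Delta\mathcal H+\sqrt\Sigma\,\dot{\mathcal W}$, $\mathcal H_0=0$, and $\dot{\mathcal W}$ is a space-time white noise.*

*(ii) Assume $d\ge4$ and $\eta_0\sim\mu_*$. Then $\{\langle h_0,\varphi^\lambda\rangle\}_\varphi$ converges in finite dimensional distributions to the Gaussian free field on $\mathbb R^{d-1}$ with covariance $\frac{\Sigma}{2\kappa}(-\Delta)^{-1}$.*

**Remark 1.7.** The noise strength $\Sigma$ equals the diffusion coefficient of the one-dimensional shock found in [FF94].

**Remark 1.8.** For $d=2,3$ we do not prove upper bounds matching Theorem 1.5, and we do not exclude stationary measures with $u_x\to0$ but $W=\infty$. We also do not treat shocks with nonzero velocity.

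### 1.4. Outline of the paper

Section 2 contains the basic properties of discrepancies, of the stationary measure in a finite slab, and of the shock height. In Section 3 we bound variances in terms of the density profile. In Section 4 we bound the density profile in terms of variances and prove Theorem 1.1. Theorem 1.4 is proved in Section 5, and Theorems 1.5 and 1.6 in Section 6, using an estimate from Appendix A.

## 2. Discrepancies, finite slabs and the height of the shock

### 2.1. Discrepancies

We construct the dynamics from independent Poisson clocks. Each clock $b$ has a rate $c_b$ and applies a map $\eta\mapsto\eta^b$ of one of three types:

- a jump to the right or to the left across a longitudinal bond, if it is possible;
- the exchange of the two ends of a transverse bond;
- the filling or emptying of a boundary site.

All these maps preserve the coordinatewise order. We write $\nabla_bg(\eta)=g(\eta^b)-g(\eta)$, and $D_zg$ for the difference between the values of $g$ at $\eta_z=1$ and at $\eta_z=0$. Let $\Delta$ be the Laplacian of the transverse lattice and $p_t$ the kernel of $e^{\kappa t\Delta}$.

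When two configurations use the same clocks, no discrepancy is created. A discrepancy disappears when it annihilates with one of opposite sign or is removed by a boundary clock. We let the labels of discrepancies follow the transverse exchanges. Then, up to its disappearance, each discrepancy has the following properties.

- **(D1)** Its transverse coordinate is a random walk with kernel $p_t$.
- **(D2)** It makes longitudinal steps at rate at most $4$. The probability of at least $k$ such steps by time $t$ is therefore at most $e^{7t-k}$.
- **(D3)** In the slab, it survives until time $t$ with probability at most $C_Ne^{-c_Nt}$.

For (D3), note that in each unit of time, with a probability depending only on $N$, the clocks empty the line of the discrepancy while no transverse clock touching this line rings.

By (D1) and (D3), the probability that two copies in the slab differ at a given site at time $t$ is at most $2N\sum_y\min\{p_t(y),C_Ne^{-c_Nt}\}$, which tends to $0$. Hence $\mu_N$ is unique.

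On $\mathbb Z^d$, consider a coupling that is invariant under transverse translations. The mean number per line of discrepancies of each sign is non-increasing in time. If it is finite, it decreases strictly whenever annihilations have positive probability.

### 2.2. The stationary measure in a finite slab

We replace $\mathbb Z^n$ by the torus $(\mathbb Z/M\mathbb Z)^n$, with $M$ a power of two, and denote the stationary measure by $\mu_{N,M}$. By uniqueness, $\mu_{N,M}\Rightarrow\mu_N$ as $M\to\infty$. We write $\hat\eta_z=\eta_z-\rho$. Part (ii) below follows a comparison argument of [Lig75].

**Lemma 2.1.** *The measure $\mu_{N,M}$ has the following properties.*

*(i) For every site $z$ and every set $F\not\ni z$, we have $\rho\le\mathbb E[\eta_z\,|\,\eta_F]\le1-\rho$.*

*(ii) The profile $m_x$ is non-decreasing and $m_x+m_{1-x}=1$. In particular $u_x=u_{1-x}$, and on $\{x\le0\}$ the function $u_x=m_x-\rho$ is non-decreasing and at most $\omega/2$.*

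*(iii) For $z=(x,y)$ with $x\le-1$,*
$$\omega u_x\le\mathbb E[\hat\eta_z\hat\eta_{z+e_1}]+C(u_{x+1}-u_x).$$

*Proof.* (i) Let $\mathcal L$ be the generator, and let $\mathcal L_0$ be the generator with both reservoirs at density $\rho$, which preserves $\nu_\rho$. Then
$$\mathcal L-\mathcal L_0=\omega\sum_{z\in\text{layer }N}\big(\eta_z+q(1-\eta_z)\big)D_z .$$
Hence the adjoint of $\mathcal L$ in $L^2(\nu_\rho)$ is $\mathcal L'+V$. Here $\mathcal L'$ generates an open exclusion process with reversed drift, and $V=\mathcal L^*1$ is a positive multiple of $\sum_{z\in\text{layer }N}\hat\eta_z$.

The process $\mathcal L'$ preserves order and $V$ is increasing. By the Feynman–Kac formula, $e^{t\mathcal L^*}1$ is an increasing function, and so is its limit $d\mu_{N,M}/d\nu_\rho$. This gives the lower bound. The upper bound follows from the symmetry $\eta_{(x,y)}\mapsto1-\eta_{(1-x,y)}$.

(ii) The identity follows from the same symmetry. Let $m^{[a,b]}$ be the profile of the system on layers $a,\dots,b$. Part (i) holds for any such system. The marginal of $\mu_{N,M}$ on layers $1-N,\dots,N-1$ is stationary for a Markov chain in which the right reservoir density in line $y$ is the conditional mean of $\eta_{(N,y)}$ given these layers. By (i) this density is at most $1-\rho$, so a monotone coupling gives $m_x\le m_x^{[1-N,N-1]}$. In the same way $m_{x+1}\ge m_{x+1}^{[2-N,N]}$. The two right-hand sides are equal by translation.

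(iii) The instantaneous current through the bond $(z,z')$, $z'=z+e_1$, is
$$j+a_+\hat\eta_z-a_-\hat\eta_{z'}-(1-q)\hat\eta_z\hat\eta_{z'},\qquad a_+=1-(1-q)\rho,\quad a_-=q+(1-q)\rho, \tag{2.1}$$
and $a_+-a_-=v$. By stationarity its mean equals the mean current from the left reservoir, which is $j-(\alpha+\gamma)u_{1-N}\le j$. This proves (iii). ∎

Property (i) passes to weak limits, for finite $F$. Any measure with this property can be sampled one site at a time, in any order, from independent uniform variables $U_z$. We set $\eta_z=1$ when $U_z$ is at most the conditional density given the earlier sites. Then
$$\mathbf 1\{U_z\le\rho\}\le\eta_z\le\mathbf 1\{U_z\le1-\rho\}. \tag{2.2}$$
On $\mathbb Z^d$, averaging over translations makes this coupling invariant under transverse translations when the measure is.

### 2.3. The height of the shock

Consider an admissible coupling on $\mathbb Z^d$. Let $W_t$ be the width of the law of $\eta_t$, and $W_t^*=\sup_{s\le t}W_s$. The terms in (1.2) are created only by jumps between layers $0$ and $1$, so $W_t\le W_0+Ct$. Also $\mathbb E|S_t(y)|\le W_t$.

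For a finitely supported $\varphi$ on $\mathbb Z^n$ we write $\varphi_r=p_r*\varphi$. With $\|\cdot\|$ the $\ell^2$ norm and $\|\nabla\varphi\|^2$ the sum of squared differences over bonds,
$$\partial_r\|\varphi_r\|^2=-2\kappa\|\nabla\varphi_r\|^2. \tag{2.3}$$
Let $J^\pm_s(y)$ be the net flux of $\eta^\pm$ from $(0,y)$ to $(1,y)$ up to time $s$, and set
$$U_t^\pm(\varphi)=\sum_y\int_0^t\varphi_{t-s}(y)\big(dJ_s^\pm(y)-j\,ds\big).$$

**Lemma 2.2.** *We have*
$$\langle S_t,\varphi\rangle=\langle S_0,\varphi_t\rangle+U^-_t(\varphi)-U^+_t(\varphi)+\mathcal N_t,\qquad \mathbb E\mathcal N_t^2\le W_t^*\|\varphi\|^2 .$$

*Proof.* Let $\xi=\eta-\eta^-$ on $\{x\le0\}$ and $\xi=\eta-\eta^+$ on $\{x\ge1\}$, so that $S(y)=\sum_x\xi(x,y)$. The longitudinal flux of $\eta$ cancels in this sum. The transverse exchanges contribute $\kappa\Delta S\,ds$ and a martingale. Thus
$$dS=\kappa\Delta S\,ds+dJ^--dJ^++d(\text{martingale}).$$
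We test this equation against $\varphi_{t-s}$. Since $\sum_x\mathbb E(\xi_s(x,y)-\xi_s(x,y'))^2\le2W_s$, the martingale term has variance at most $2\kappa W_t^*\int_0^t\|\nabla\varphi_r\|^2dr$. The bound follows from (2.3). ∎

## 3. Variance bounds in terms of the density profile

In this section and the next we assume $n\ge3$ and work under $\mu=\mu_{N,M}$. We fix $\theta$ with
$$\max\Big(0,\,2-\frac n2\Big)<\theta<\frac4{n+4},\qquad\text{and set}\qquad\sigma=\theta+\frac n2-2>0 . \tag{3.1}$$
Such a $\theta$ exists exactly when $n\ge3$, and it satisfies $\theta<4/7$. We also define
$$L=\max\Big(1,\ \max_x\,(1+|x|)u_x\Big).$$
Our goal is to bound $L$ uniformly in $N$. The first half of the argument is the following.

**Proposition 3.1.** *There exists $M_0(N)$ such that the following holds for $M\ge M_0(N)$. Let $Q$ be a cube of side $\ell$ in the slab, contained in $\{|x|\le R\}$, with $\ell^2\le R$. Let $f$ be a function of $\eta_Q$ with $\|D_zf\|_\infty\le\ell^{-d}$ for all $z$. Then, for all $t\ge0$,*
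$$\operatorname{Var}_\mu(P_tf)\lesssim L^\theta R\,\ell^{-4}(\ell^2+t)^{-\sigma}.$$

The proof starts from the identity
$$\operatorname{Var}_\mu(P_tf)=\int_t^\infty\sum_bc_b\,\mathbb E_\mu(\nabla_bP_rf)^2\,dr, \tag{3.2}$$
which follows by differentiating $\mathbb E_\mu(P_rf)^2$.

### 3.1. Cancellations in a box

We assign each clock to one of the sites it acts on, and write $b\in B$ if this site lies in $B$. Fix $\varepsilon_1\in(0,1/4)$ so small that
$$\frac n2\Big(\frac12+\varepsilon_1\Big)-\frac{1-\varepsilon_1}{\theta}\le-1, \tag{3.3}$$
which is possible by (3.1). In the next lemma, bounding each clock separately would give $a^2T^2w^n$.

**Lemma 3.2.** *Let $T\ge1$ and $w=T^{1/2+\varepsilon_1}$. Let $B$ be a box with longitudinal side at most $T$ and transverse sides at most $2w$. Let $B'$ be the set of sites of the slab within longitudinal distance $10T+1$ and transverse distance $w+1$ of $B$. Assume that $B'$ lies in $\{x\le0\}$ or in $\{x\ge1\}$, and that $u_x\le\bar u$ on $B'$. Assume that $g$ satisfies*
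$$\|D_zP_sg\|_\infty\le a\,e^{\operatorname{dist}(z,B)/\sqrt T}\qquad\text{for all }z\text{ and }0\le s\le T,$$
*where $\operatorname{dist}$ is the transverse distance. Then*
$$\int_0^T\sum_{b\in B}c_b\,\mathbb E_\mu(\nabla_bP_sg)^2ds\lesssim a^2T^2w^n\Big(\frac1T+w^{n/2}\,\bar u^{\,1-\varepsilon_1}\Big). \tag{3.4}$$

*Proof.* By symmetry we may assume $B'\subset\{x\le0\}$. Run the stationary process on $[0,T]$, and let $\widetilde N_b$ be the compensated clocks. Then $g(\eta_T)-P_Tg(\eta_0)$ is the sum of the orthogonal martingales
$$\mathcal M_b=\int_0^T\nabla_bP_{T-s}g(\eta_{s-})\,d\widetilde N_b(s).$$
With $\mathcal M=\sum_{b\in B}\mathcal M_b$, the left-hand side of (3.4) equals $\mathbb E\mathcal M^2=\mathbb E[\mathcal M\,g(\eta_T)]$.

Let $\eta'$ be the process with the same initial state and with the clocks in $B$ switched off. Conditionally on $\eta_0$ and the clocks outside $B$, the variable $\mathcal M$ has mean zero. Hence it is orthogonal to every function of $\eta'_T$. Let $G$ be obtained from $g$ by averaging the coordinates in $B'$ with respect to $\nu_\rho$.

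By (2.2), with the sites of $B'$ sampled last, we can construct $\tilde\eta\le\eta_T$ with two properties. It equals $\eta_T$ outside $B'$, and on $B'$ it has law $\nu_\rho$ independently of the outside. Therefore
$$\mathbb E\mathcal M^2=\mathbb E[\mathcal M(Z_1+Z_2+Z_3)],$$
where
$$Z_1=g(\eta_T)-g(\tilde\eta),\qquad Z_2=g(\tilde\eta)-G(\eta_T),\qquad Z_3=G(\eta_T)-G(\eta_T').$$
Note that $|B'|\lesssim Tw^n$, and that the number $\mathcal K$ of rings in $B$ is Poisson with mean $O(T^2w^n)$.

**Step 1.** We have $|Z_1|\lesssim a\sum_{z\in B'}(\eta_T-\tilde\eta)_z$, and each summand takes values in $\{0,1\}$ and has mean at most $\bar u$. Hence the norm of $Z_1$ in $L^{1/(1-\varepsilon_1)}$ is $O(aTw^n\bar u^{1-\varepsilon_1})$.

The quadratic variation of $\mathcal M$ is $O(a^2\mathcal K)$. By the Burkholder–Davis–Gundy inequality, the norm of $\mathcal M$ in $L^{1/\varepsilon_1}$ is $O(aTw^{n/2})$. Hölder's inequality gives
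$$\mathbb E|\mathcal MZ_1|\lesssim a^2T^2w^{3n/2}\,\bar u^{\,1-\varepsilon_1}.$$

**Step 2.** The Efron–Stein inequality for the product measure on $B'$ gives $\mathbb EZ_2^2\lesssim a^2Tw^n$.

**Step 3.** Discrepancies between $\eta$ and $\eta'$ are created only by rings in $B$. At each such ring we delete the labels on the sites involved and create at most two new labels. Each label then satisfies (D1) and (D2) until it disappears.

Since $D_zG=0$ on $B'$, a label contributes to $|Z_3|$ only if it ends at a site $z\notin B'$, and then it contributes at most $ae^{\operatorname{dist}(z,B)/\sqrt T}$. By (D1), its transverse displacement divided by $\sqrt T$ has bounded exponential moments of every order. Together with (D2), this shows that it ends outside $B'$ with probability $O(e^{-T^{\varepsilon_1}})$. By the Cauchy–Schwarz inequality, conditionally on the past at its creation, its contribution has $L^2$ norm $O(ae^{-T^{\varepsilon_1}/4})$. Summing over the labels in order of creation,
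$$\|Z_3\|_2\lesssim ae^{-T^{\varepsilon_1}/4}\sum_{i\ge1}\mathbb P(2\mathcal K\ge i)^{1/2}\lesssim a .$$

**Summary of the proof.** We have shown that
$$\|\mathcal M\|_2^2\lesssim a^2T^2w^{3n/2}\bar u^{\,1-\varepsilon_1}+\|\mathcal M\|_2\,a\sqrt{Tw^n},$$
which implies (3.4). ∎

### 3.2. Proof of Proposition 3.1

We take $M\ge2N$, so that $\ell\le M$. Let $\Lambda=2^i(\ell^2+t)$ for some $i\ge0$, and let $I=\{r:\Lambda\le\ell^2+r<2\Lambda\}$. It suffices to show that $I$ contributes
$$O\big(L^\theta R\,\ell^{-4}\Lambda^{-\sigma}\big) \tag{3.5}$$
to (3.2). Let $p_r(y,Q)$ be the probability that the transverse walk from $y$ lies in the projection of $Q$ at time $r$, so that $\sum_yp_r(y,Q)=\ell^n$. Following a single discrepancy and using (D1)–(D3),
$$\|D_{(x,y)}P_rf\|_\infty\le\ell^{-d}\min\big\{p_r(y,Q),\ e^{7r-(|x|-R)},\ C_Ne^{-c_Nr}\big\}. \tag{3.6}$$

If $\Lambda>2M^2$, then $r\ge\Lambda/2$ on $I$. The product of the first and third bounds in (3.6) shows that $I$ contributes $O(N\Lambda C_Ne^{-c_N\Lambda/2})$. This is at most $\Lambda^{-2-\sigma}\le\ell^{-4}\Lambda^{-\sigma}$ when $M\ge M_0(N)$. From now on we assume $\Lambda\le2M^2$.

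The product of the first and second bounds shows that the clocks with $|x|>R+20\Lambda$ contribute $O(\Lambda e^{-6\Lambda})$, which is negligible. For the remaining clocks we use the standard heat kernel bound on the torus. For $\Lambda\le\ell^2+r\le3\Lambda$ it gives
$$\|D_{(x,y)}P_rf\|_\infty\le a(y):=C\ell^{-1}\Lambda^{-n/2}e^{-|y-y_0|/\sqrt\Lambda},\qquad\sum_ya(y)^2\lesssim\ell^{-2}\Lambda^{-n/2},$$
where $y_0$ is a point in the projection of $Q$.

We split each half of the slab into shells $X\le1+|x|<2X$, where $X$ is a power of two and $X\lesssim R\Lambda/\ell^2$. For such a shell let
$$T=\big(\min(X,\Lambda)/L\big)^\theta .$$
We claim that the clocks of the shell contribute
$$O\Big(\Lambda X\,T^{-1}\sum_ya(y)^2\Big). \tag{3.7}$$
If $T$ is below a large constant, this follows by bounding each clock separately.

Otherwise we cover $I$ by $O(\Lambda/T)$ intervals of length $T$. We also partition the shell into boxes as in Lemma 3.2, with transverse sides between $w/2$ and $2w$, and with $O(X/T)$ boxes in the longitudinal direction. Since $T\le\min(X,\Lambda)^{4/7}$, we have $w\le\sqrt\Lambda$, and each $B'$ lies in the same half of the slab at distance at least $X/4$ from the center. We may therefore take $\bar u\lesssim L/X\le T^{-1/\theta}$. By (3.3), the bracket in (3.4) is then $O(1/T)$.

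We apply Lemma 3.2 to $g=P_rf$, where $r$ is the left endpoint of one of the intervals, with $a=\max_Ba(y)$. This satisfies $a^2w^n\lesssim\sum a(y)^2$, where the sum is over the projection of $B$. Summing over the boxes and the intervals proves (3.7).

Finally, the sum of $X/T$ over all shells is $O(L^\theta\Lambda^{1-\theta}R/\ell^2)$. So the total contribution of $I$ is $O(L^\theta R\,\ell^{-4}\Lambda^{2-\theta-n/2})$, which is (3.5). ∎

## 4. Density profile on the coexistence line: Proof of Theorem 1.1

We take $M\ge M_0(N)$ and prove that $u_x\lesssim L^\theta(1+|x|)^{-1-\varepsilon}$. We use the entropy method of [GPV88], together with a bound on the entropy flux in the spirit of [Fri90].

### 4.1. Entropy flux

For $0\le k<N$ let $\mathbb H_k=\{x\le-k\}$, and let $f_k$ be the density with respect to $\nu_\rho$ of the marginal of $\mu$ on $\mathbb H_k$. For a bond $e$, let $\nabla_e$ be the gradient for the exchange of its two ends. We define the entropy and the Dirichlet form per line by
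$$H_k=M^{-n}\,\mathbb E_\mu\log f_k,\qquad\mathcal D_k=M^{-n}\sum_{e\subset\mathbb H_k}\big\|\nabla_e\sqrt{f_k}\big\|^2_{L^2(\nu_\rho)} .$$
By convexity, $\mathcal D_k$ is non-increasing in $k$.

**Lemma 4.1.** *For $1\le k<N$ we have $\mathcal D_k\lesssim\min(1,H_{k-1}-H_k)$.*

*Proof.* Write $f=f_k$. For $z$ in layer $-k$ let $\psi_z=\mathbb E_\mu[\hat\eta_{z+e_1}\,|\,\eta_{\mathbb H_k}]$. Let $\mathcal L_0$ be the generator on $\mathbb H_k$ with both reservoirs at density $\rho$. Stationarity of $\mu$, applied to $\log f$, gives
$$0=\mathbb E_\mu\mathcal L_0\log f+\sum_{z\in\text{layer }-k}\mathbb E_\mu\big[\psi_z\,(\eta_z+q(1-\eta_z))\,D_z\log f\big].$$
We use the inequality $a\log(b/a)\le b-a-(\sqrt b-\sqrt a)^2$ and the invariance of $\nu_\rho$ under $\mathcal L_0$. They bound the first term by
$$-cM^n\mathcal D_k-c\sum_{z\in\text{layer }-k}\big\|D_z\sqrt f\big\|^2_{L^2(\nu_\rho)} .$$
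By Lemma 2.1(i), changing one coordinate changes $f$ by a bounded factor, so $|D_z\log f|\lesssim|D_z\sqrt f|/\sqrt f$. The Cauchy–Schwarz inequality now yields
$$M^n\mathcal D_k\lesssim\sum_z\mathbb E_\mu\psi_z^2 .$$
The right-hand side is at most $M^n$. It is also at most $M^n(H_{k-1}-H_k)$, by Pinsker's inequality and the superadditivity of entropy relative to a product measure. ∎

### 4.2. Two recursive inequalities

Fix $\varepsilon\in(0,1/10)$ such that $(1-\varepsilon)(2+\sigma)\ge2+3\varepsilon$. Let $R\le N/8$ be a large power of two, and let $\ell$ be a power of two with $R^{1-\varepsilon}/4\le\ell^2\le R^{1-\varepsilon}$. We write $\bar\eta_F$ for the average of $\eta$ over a set $F$. By Proposition 3.1, every cube $Q\subset\{|x|\le3R\}$ of side $\ell$ satisfies
$$\operatorname{Var}_\mu(\bar\eta_Q)\lesssim L^\theta R\,\ell^{-4-2\sigma}\lesssim L^\theta R^{-1-3\varepsilon}. \tag{4.1}$$

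**Lemma 4.2.** *We have*
$$\mathcal D_{2R}\lesssim R^{-\varepsilon}\mathcal D_R+u_{-R}^2+L^\theta R^{-1-3\varepsilon}. \tag{4.2}$$

*Proof.* By Lemma 4.1 and monotonicity, $R\,\mathcal D_{2R}\lesssim H_R-H_{2R}$. Partition $\mathbb H_R\setminus\mathbb H_{2R}$ into cubes $Q$ of side $\ell$. By the chain rule and convexity, $M^n(H_R-H_{2R})$ is at most the sum over $Q$ of the mean relative entropy of $\eta_Q$ given $\eta_{\mathbb H_R\setminus Q}$. We split each term into the entropy of the particle number in $Q$ and the entropy of the configuration given this number.

For the second part we use the logarithmic Sobolev inequality of [Yau97]. It states that, for the uniform measure on the configurations in $Q$ with a given particle number, every density $f$ has entropy at most $C\ell^2\sum_{e\subset Q}\|\nabla_e\sqrt f\|^2$, with $C$ depending only on $d$. These parts therefore sum to $O(M^n\ell^2\mathcal D_R)$.

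For the first part, note that
$$\nu_\rho(\bar\eta_Q=s)\ge(\ell^d+1)^{-1}\exp\big(-\ell^d(s-\rho)^2/\chi\big)$$
for every possible value $s$. Hence this part is at most $\log(\ell^d+1)+\ell^d\,\mathbb E_\mu(\bar\eta_Q-\rho)^2/\chi$. Altogether,
$$H_R-H_{2R}\lesssim\ell^2\mathcal D_R+R\Big(\ell^{-d}\log\ell+u_{-R}^2+\max_Q\operatorname{Var}_\mu\bar\eta_Q\Big).$$
Since $d\ge4$, we have $\ell^{-d}\log\ell\lesssim R^{-1-3\varepsilon}$. The result follows from (4.1). ∎

**Lemma 4.3.** *We have*
$$u_{-4R}\lesssim\frac{u_{-R}}R+(\log R)^2\sqrt{\frac{\mathcal D_R}R}+(\log R)^4R^{-\varepsilon}\mathcal D_R+L^\theta R^{-1-3\varepsilon}. \tag{4.3}$$

*Proof.* For a permutation $\pi$ of the sites of $\mathbb H_R$, let $\mathsf d(\pi)=\|\sqrt{f_R}\circ\pi-\sqrt{f_R}\|_{L^2(\nu_\rho)}$. This quantity is subadditive under composition. For a function $F$ and an event $E$ depending on $\mathbb H_R$,
$$|\mathbb E_\mu F\circ\pi-\mathbb E_\mu F|\le2\|F\|_\infty\mathsf d(\pi),\qquad\mu(E)\le2\mu(\pi^{-1}E)+2\mathsf d(\pi)^2. \tag{4.4}$$
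Let $\mathsf d_x$ be the maximum of $\mathsf d$ over the exchanges of bonds in $\mathbb H_R$ that touch layer $x$. By invariance under transverse translations, $\sum_x\mathsf d_x^2\lesssim\mathcal D_R$. We recall that the transposition of the endpoints of a path is a product of exchanges in which each bond of the path appears at most twice.

Fix $-3R\le x<-2R$ and $z=(x,0)$. Let $k=\lceil(\log R)^2\rceil$ and $\mathcal A=\{z+e_1+ie_2:0\le i<k\}$.

**Step 1.** We transpose $z+e_1$ with each site of $\mathcal A$ and use (4.4). This gives
$$\mathbb E[\hat\eta_z\hat\eta_{z+e_1}]\le\mathbb E[\hat\eta_z(\bar\eta_{\mathcal A}-\rho)]+Ck\,\mathsf d_{x+1}.$$
By Lemma 2.1(i), $\mathbb E[\hat\eta_z\,|\,\eta_{\mathcal A}]$ is nonnegative, and its mean is $u_x$. Hence, with $E=\{\bar\eta_{\mathcal A}>\rho+\frac34\omega\}$,
$$\mathbb E[\hat\eta_z(\bar\eta_{\mathcal A}-\rho)]\le\tfrac34\omega u_x+\mu(E).$$
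The first term can be absorbed in the left-hand side of Lemma 2.1(iii). We obtain
$$u_x\lesssim(u_{x+1}-u_x)+k\,\mathsf d_{x+1}+\mu(E). \tag{4.5}$$

**Step 2.** Let $Q=\{x+2,\dots,x+\ell+1\}\times\{0,\dots,\ell-1\}^n$. Let $\pi$ exchange the sites of $\mathcal A$ with $k$ distinct uniformly chosen sites of $Q$. Using paths that first run inside layer $x+1$ and then along a line,
$$\mathsf d(\pi)\lesssim k\Big(\ell\,\mathsf d_{x+1}+\sum_{i=1}^{\ell+1}\mathsf d_{x+i}\Big). \tag{4.6}$$
By Hoeffding's inequality for sampling without replacement, the average of $\mu(\pi^{-1}E)$ over $\pi$ is at most
$$e^{-ck}+\mu\big(\bar\eta_Q>\rho+\tfrac58\omega\big).$$
By Lemma 2.1(ii), $\mathbb E\bar\eta_Q\le\rho+\omega/2$. Chebyshev's inequality and (4.1) bound the last display by $CL^\theta R^{-1-3\varepsilon}$.

**Summary of the proof.** We bound $\mu(E)$ in (4.5) by (4.4), and average over the $R$ values of $x$. The left-hand side is at least $u_{-4R}$, and the first term on the right telescopes. The average of $\mathsf d_{x+1}$ is $O(\sqrt{\mathcal D_R/R})$. The average of the square of the right-hand side of (4.6) is $O(k^2\ell^2\mathcal D_R/R)$. This gives (4.3). ∎

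### 4.3. Proof of Theorem 1.1

Since $u\le1$ and $\mathcal D_R\lesssim1$, squaring (4.3) gives
$$u_{-4R}^2\lesssim R^{-\varepsilon}\mathcal D_R+L^\theta R^{-1-3\varepsilon}.$$
Here we used that the bound is trivial when its last term exceeds $1$. We insert this into (4.2) at scale $4R$ and obtain, for $R\le N/32$,
$$\mathcal D_{8R}\lesssim R^{-\varepsilon}\mathcal D_R+L^\theta R^{-1-3\varepsilon}.$$
Starting from $\mathcal D\lesssim1$ and iterating $\lceil2/\varepsilon\rceil$ times, we find $\mathcal D_R\lesssim L^\theta R^{-1-3\varepsilon}$ for all powers of two $R\le N/8$. Then (4.3) becomes
$$u_{-4R}\lesssim u_{-R}/R+L^\theta R^{-1-\varepsilon}.$$
Applying this twice gives $u_{-R}\lesssim L^\theta R^{-1-\varepsilon}$ in the same range. By Lemma 2.1(ii),
$$u_x\lesssim L^\theta(1+|x|)^{-1-\varepsilon}\qquad\text{for all }x .$$
By the definition of $L$, this implies $L\lesssim L^\theta$. Since $L$ is finite and $\theta<1$, we conclude that $L\lesssim1$, uniformly in $N$ and $M\ge M_0(N)$. Letting $M\to\infty$ finishes the proof. ∎

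## 5. Standing shocks: Proof of Theorem 1.4

Let $\mu_*$ be a subsequential limit of $\mu_N$. It is stationary, it is invariant under transverse translations, and it satisfies Lemma 2.1(i) and (ii). By (2.2) and Theorem 1.1, it is a standing shock. In this section $m_x$ and $u_x$ refer to $\mu_*$.

### 5.1. Extremality and mixing

For a local function $f$ and fixed $t$, the functions $P_tf$ in the finite slabs converge uniformly to $P_tf$ on $\mathbb Z^d$. Since $L\lesssim1$, Proposition 3.1 gives
$$\operatorname{Var}_{\mu_*}(P_tf)\le C_f\,t^{-\sigma}. \tag{5.1}$$
If $\mu_*=(\mu'+\mu'')/2$ with $\mu',\mu''$ stationary, then $|\mathbb E_{\mu'}f-\mathbb E_{\mu_*}f|^2\le2\operatorname{Var}_{\mu_*}(P_tf)\to0$. So $\mu_*$ is extremal.

Let $g$ be another local function, and let $\tau_y$ denote transverse translation. For fixed $t$, the difference $P_t(f\,\tau_yg)-(P_tf)(\tau_yP_tg)$ tends to $0$ uniformly as $|y|\to\infty$. By (5.1),
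$$\limsup_{|y|\to\infty}|\operatorname{Cov}_{\mu_*}(f,\tau_yg)|\le C_{f,g}\,t^{-\sigma}$$
for every $t$, which proves mixing.

Suppose that $\mu_*$ is a product measure. Its current does not depend on $x$, so it equals its limit $j>0$ as $x\to-\infty$. Stationarity applied to $(\eta_z-m_x)(\eta_{z+e_1}-m_{x+1})$, with $z=(x,0)$, gives $j(m_{x+1}-m_x)=0$ for every $x$. This contradicts $W(\mu_*)<\infty$.

### 5.2. Convergence

Let $\tilde\eta_t$ be the process started from $\nu_*$, with profile $\tilde m_x(t)\in[\rho,1-\rho]$.

**Step 1.** We first bound the width. For $K\ge0$, consider the translate of $\mu_*$ with profile $m_{x+K}$. By (2.2), we can couple it with $\nu_*$ so that $\tilde\eta_0$ exceeds it only on $\{x\ge1\}$. The mean number per line of such discrepancies is $\epsilon_K=\sum_{x>K}u_x$. This number does not increase, so $\sum_x(\tilde m_x(t)-m_{x+K})_+\le\epsilon_K$. Therefore
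$$\sum_{x\le-2K}(\tilde m_x(t)-\rho)\le2\epsilon_K\qquad\text{for all }t\ge0, \tag{5.2}$$
and the symmetric bound holds on the right. The case $K=0$ gives $\sup_tW(\nu_*P_t)<\infty$.

**Step 2.** Using (2.2), we couple $\eta_0\sim\mu_*$ and $\tilde\eta_0\sim\nu_*$ between the same pair $\eta^\pm_0$. Let
$$\Gamma(t)=\sum_x\mathbb P\big(\eta_t(x,0)\ne\tilde\eta_t(x,0)\big).$$
It decreases to a limit $\Gamma$. By (5.2), the tails of this sum are small uniformly in $t$. Let $\bar{\mathbb P}$ be a limit point of the time averages of the joint law of the four configurations. It is stationary and has $\Gamma$ discrepancies per line on average, so no annihilation occurs under $\bar{\mathbb P}$.

As in [Lig76], this forces $\eta\le\tilde\eta$ or $\eta\ge\tilde\eta$ almost surely. Indeed, every layer contains a hole of $\eta^+$, and transverse exchanges can rearrange a layer at will. A discrepancy can thus be moved one step to the right by first placing a hole next to it. In this way finitely many rings bring two opposite discrepancies to the ends of a longitudinal bond, and one more ring annihilates them.

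**Step 3.** Let $Z_t(y)=\sum_x(\eta_t-\tilde\eta_t)(x,y)$, and let $\varphi$ be the uniform probability on a transverse cube. By Step 2, $\bar{\mathbb E}|\langle Z,\varphi\rangle|=\Gamma$.

Now subtract the identities of Lemma 2.2 for $\eta$ and $\tilde\eta$. The terms $U^\pm$ cancel, and both widths are bounded. By translation invariance,
$$\mathbb E|\langle Z_t,\varphi\rangle|\le\mathbb E|\langle Z_0,\varphi\rangle|+C\|\varphi\|\qquad\text{for all }t.$$
The tails in $x$ are uniformly small, so $\Gamma$ obeys the same bound. As the cube grows, $\|\varphi\|\to0$. By the ergodic theorem in each layer, $\langle Z_0,\varphi\rangle$ converges in $L^1$ to $\sum_x(m_x-\rho_x)$, which vanishes because $u_x=u_{1-x}$. Hence $\Gamma=0$.

**Summary of the proof.** We have shown that $\nu_*P_t\Rightarrow\mu_*$. In particular $\mu_*$ does not depend on the subsequence, and $\mu_N\Rightarrow\mu_*$. ∎

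## 6. Fluctuations of the shock: Proofs of Theorems 1.5 and 1.6

In this section $d\ge2$, and we consider an admissible coupling on $\mathbb Z^d$.

### 6.1. Linearization

Let $\zeta=\eta^--\rho$ on $\{x\le0\}$ and $\zeta=\eta^+-(1-\rho)$ on $\{x\ge1\}$. Let $M^\perp_s(z)$ be the compensated sum of the jumps of $\zeta(z)$ caused by transverse exchanges. We define
$$I_t(\varphi)=\sum_{|x|\le vt}\sum_y\varphi_t(y)\zeta_0(x,y),\qquad \mathcal M_t(\varphi)=\int_0^t\sum_{|x|\le v(t-s)}\sum_y\varphi_{t-s}(y)\,dM^\perp_s(x,y),$$
$$\mathcal R_t(\varphi)=\|\varphi\|^2+\int_0^t(1+r)^{-1/12}\|\varphi_r\|^2dr .$$
By (2.3) and an integration by parts,
$$(1+t)^{1/2}\|\varphi_t\|^2+\int_0^t(1+r)^{1/2}\|\nabla\varphi_r\|^2dr\lesssim\mathcal R_t(\varphi). \tag{6.1}$$

**Lemma 6.1.** *We have*
$$\mathbb E\big(\langle S_t,\varphi\rangle-\langle S_0,\varphi_t\rangle-I_t(\varphi)-\mathcal M_t(\varphi)\big)^2\lesssim W_t^*\|\varphi\|^2+\mathcal R_t(\varphi).$$
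*The predictable quadratic variation of $\mathcal M_t(\varphi)$ is within $O(\mathcal R_t(\varphi))$, in $L^1$, of*
$$4\kappa v\chi\int_0^tr\|\nabla\varphi_r\|^2dr=2v\chi\Big(\int_0^t\|\varphi_r\|^2dr-t\|\varphi_t\|^2\Big). \tag{6.2}$$

*Proof.* By Lemma 2.2 it suffices to study $U^\pm$. Let $X_r$ be the random walk on $\mathbb Z$ that jumps to the right at rate $a_+$ and to the left at rate $a_-$, with $a_\pm$ as in (2.1). Its drift is $v$. Let $k_r(x)=\mathbb P_x(X_r\ge1)$, $G_r=k_r-k_0$, and $k'_r(x)=k_r(x+1)-k_r(x)$. Standard random walk estimates give
$$\sum_xk_r'(x)^2\lesssim(1+r)^{-1/2},\qquad\sum_x\big(G_r(x)-\mathbf 1\{-vr\le x\le0\}\big)^2\lesssim(1+r)^{1/2}. \tag{6.3}$$

Write $\hat\eta=\eta^--\rho$. We apply Dynkin's formula to $\sum_zG_{t-s}(x)\varphi_{t-s}(y)\hat\eta_s(z)$, which vanishes at $s=t$. By (2.1) and the choice of $k$ and $\varphi_r$, the terms linear in $\hat\eta$ cancel, while $k_0$ produces the flux $J^-$. With $r=t-s$, we obtain
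$$U_t^-=\sum_zG_t(x)\varphi_t(y)\hat\eta_0(z)+\int_0^t\sum_zG_r(x)\varphi_r(y)\,dM_s^{\perp,-}(z)+\int_0^t\sum_zk_r'(x)\varphi_r(y)\Big(d\widetilde J_s(z)-(1-q)\hat\eta_s(z)\hat\eta_s(z+e_1)\,ds\Big).$$
Here $M^{\perp,-}$ is the transverse martingale of $\eta^-$, and $\widetilde J(z)$ is the compensated flux of $\eta^-$ through $(z,z+e_1)$.

By (6.1) and (6.3), replacing $G_r$ by $\mathbf 1\{-vr\le x\le0\}$ in the first two terms causes a mean square error $O(\mathcal R_t)$. The integral against $\widetilde J$ has variance $O(\mathcal R_t)$ by (6.3). The quadratic term has mean square $O(\mathcal R_t)$ by (6.3) and Proposition A.1.

For $\eta^+$ the rates $a_\pm$ are interchanged, and $G_r$ is approximated by $-\mathbf 1\{1\le x\le vr\}$. This proves the first claim.

The predictable quadratic variation of $\mathcal M_t$ is
$$\kappa\int_0^t\sum_{y\sim y'}(\varphi_r(y)-\varphi_r(y'))^2\sum_{|x|\le vr}(\zeta_s(x,y)-\zeta_s(x,y'))^2\,ds,$$
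where the first sum is over transverse bonds. At a fixed time, the terms of the inner sum on either side of the origin are independent with mean $2\chi$. So this sum is within $O((1+r)^{1/2})$ of $4v\chi r$ in $L^1$. The second claim follows from (6.1) and (2.3). ∎

### 6.2. Proof of Theorem 1.5

Take $\varphi=\mathbf 1_{\{0\}}$, so that $\|\varphi_r\|^2=p_{2r}(0)\sim cr^{-n/2}$. Let $b_t=t^{1/4}$ if $d=2$ and $b_t=\sqrt{\log t}$ if $d=3$. Then (6.2) is of order $b_t^2$, and $\mathcal R_t=o(b_t^2)$. The jumps of $\mathcal M_t$ are bounded, so the martingale central limit theorem gives $\mathbb E|\mathcal M_t|\ge cb_t$ for large $t$.

The variable $Y=\langle S_0,\varphi_t\rangle+I_t$ depends only on the initial state, and $\mathcal M_t$ has conditional mean zero given this state. Hence $\mathbb E|Y|\le\mathbb E|Y+\mathcal M_t|$, and so $\mathbb E|\mathcal M_t|\le2\mathbb E|Y+\mathcal M_t|$. By Lemma 6.1,
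$$cb_t\le2W_t+C\sqrt{W_t^*}+o(b_t).$$
Thus $W_t^*\gtrsim b_t$ for large $t$, for every admissible coupling.

This gives the stated lower bounds. It also excludes standing shocks, for which $W_t$ is constant. Finally, if $W(\mu_N)$ were bounded along a subsequence, a limit point would be a standing shock by (2.2) and Fatou's lemma. ∎

### 6.3. Proof of Theorem 1.6

We have $\|\varphi^\lambda_r\|^2\le C_\varphi\lambda^{-2}(1+r/\lambda^2)^{-n/2}$. Hence $\mathcal R_t(\varphi^\lambda)=O(\lambda^{-1/6})$ for $t=O(\lambda^2)$, and this holds uniformly in all $t$ when $n\ge3$. The jumps of $\mathcal M_t(\varphi^\lambda)$ tend to zero uniformly.

(i) Here $S_0=0$. By the hydrodynamic limit [Rez91], the rescaled density converges to the entropy solution of $\partial_tm+(1-q)\partial_x[m(1-m)]=0$. The increasing step from $\rho$ to $1-\rho$ is a stationary entropy solution. Together with (D2), this gives $W_t^*=o(t)$. The error in Lemma 6.1 therefore vanishes in the limit.

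The terms $I$ are sums of independent variables, and they converge jointly to Gaussian variables. By the martingale central limit theorem, applied conditionally on the initial state, the terms $\mathcal M$ converge jointly to Gaussian variables independent of the former.

It remains to compute the covariances. For $t\le t'$ and test functions $\varphi,\psi$, let
$$g(s)=\big\langle e^{\kappa(t-s)\Delta}\varphi,\ e^{\kappa(t'-s)\Delta}\psi\big\rangle_{L^2(\mathbb R^n)} .$$
The terms $I$ contribute $2v\chi\,t\,g(0)$. By the computation leading to (6.2), the terms $\mathcal M$ contribute $2v\chi\int_0^t(t-s)g'(s)\,ds$. The sum is $2v\chi\int_0^tg(s)\,ds$. Since $2v\chi/\omega^2=\Sigma$, dividing by $\omega^2$ gives the covariance of $\mathcal H$.

(ii) By stationarity, $S_t$ has the law of $S_0$, and $W_t^*$ is constant. Fix $\lambda$ and let $t\to\infty$. Since $n\ge3$,
$$\mathbb EI_t^2\lesssim(1+t)\|\varphi_t^\lambda\|^2\to0 .$$
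By transverse mixing in each layer and $W(\mu_*)<\infty$, the term $\langle S_0,\varphi_t^\lambda\rangle$ converges in $L^1$ to $\mathbb ES_0(0)\sum_y\varphi^\lambda(y)=0$.

We choose $t=t(\lambda)\gg\lambda^2$ so large that both terms tend to zero as $\lambda\to\infty$. By Lemma 6.1 and the martingale central limit theorem, $\langle S_0,\varphi^\lambda\rangle$ converges to a centered Gaussian variable with variance
$$2v\chi\int_0^\infty\|e^{\kappa r\Delta}\varphi\|^2dr=\frac{v\chi}\kappa\,\langle\varphi,(-\Delta)^{-1}\varphi\rangle .$$
Dividing by $\omega^2$ and using linearity in $\varphi$ concludes the proof. ∎

## Appendix A. The quadratic part of the current

The following estimate is a form of the Boltzmann–Gibbs principle; see [CLO01, GJ14] for closely related bounds.

**Proposition A.1.** *Let $d\ge2$, let $\eta_s$ be the stationary ASEP with law $\nu_a$, and let $\hat\eta=\eta-a$. Let $c_r(z)$ be deterministic coefficients, and write $\sum_zc_r(z)^2=(1+r)^{-1/2}g(r)$. Then*
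$$\mathbb E\Big(\int_0^t\sum_zc_{t-s}(z)\,\hat\eta_s(z)\hat\eta_s(z+e_1)\,ds\Big)^2\lesssim\int_0^t(1+r)^{-1/12}g(r)\,dr .$$

*Proof.* We use the Kipnis–Varadhan inequality for non-reversible stationary processes [CLO01, Lemma 4.3]:
$$\mathbb E\Big(\int_0^tV_s(\eta_s)\,ds\Big)^2\lesssim\int_0^t\|V_s\|_{-1}^2\,ds .$$
Here $\|V\|_{-1}$ is the supremum of $\mathbb E_{\nu_a}[VF]$ over local functions $F$ with $\sum_e\mathbb E_{\nu_a}(\nabla_eF)^2\le1$.

Fix $r$. Let $k=\lceil(1+r)^{1/3}\rceil$ and $K=\{ie_1+i'e_2:1\le i\le k,\ 0\le i'<k\}$. For $w\in K$ let $V^w=\sum_zc_r(z)\hat\eta_z\hat\eta_{z+w}$, and let $\bar V$ be the average of $V^w$ over $K$.

Telescoping along a shortest path in $K$ from $e_1$ to $w$, we write
$$V^{e_1}-V^w=\sum_{e=(z,z')}F_e\,(\eta_z-\eta_{z'}).$$
Each $F_e$ is a linear combination of variables $\hat\eta$ at sites outside $e$. By orthogonality, $\sum_e\mathbb EF_e^2\le2k\sum_zc_r(z)^2$. We also have
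$$\mathbb E[F_e(\eta_z-\eta_{z'})F]=-\tfrac12\,\mathbb E[F_e(\eta_z-\eta_{z'})\nabla_eF].$$
The Cauchy–Schwarz inequality and averaging over $w$ give
$$\|V^{e_1}-\bar V\|_{-1}^2\lesssim k\sum_zc_r(z)^2\lesssim(1+r)^{-1/6}g(r).$$

The pairs $\{z,z+w\}$ are all distinct, so $\mathbb E\bar V^2\le k^{-2}\sum_zc_r(z)^2\le(1+r)^{-7/6}g(r)$. By the Minkowski and Cauchy–Schwarz inequalities, the time integral of $\bar V$ has mean square at most
$$\Big(\int_0^t(1+r)^{-7/12}g(r)^{1/2}dr\Big)^2\le\int_0^\infty(1+r)^{-13/12}dr\int_0^t(1+r)^{-1/12}g(r)\,dr .$$
Combining the two bounds concludes the proof. ∎
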